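\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theo}{Theorem}
\newtheorem{Lemma}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Prop}[Theo]{Proposition}

\def\eps{\varepsilon}
\def\Var{\textup{Var}}
\def\Cp{\textup{Cap}}
\def\En{{\cal E}}
\def\T{{\cal T}}
\def\1{\mathbf{1}}

\begin{document}
\title{The General Structured Coalescent: \\ Capacity and the Number of Ancestral Lineages}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a structured coalescent, ancestral lineages move independently between species or locations and can merge when they are together. We prove that the expected number of lineages at time $t$ always lies between one and two times a capacity defined by the law of two lineages. The migration, the coalescence rates and the sample are arbitrary, and both constants are optimal. We then obtain exact asymptotics. Inside any species tree, the gene tree comes down from infinity at a speed equal to the effective conductance of the species tree. The same law holds when each species occupies a vertex-transitive habitat, if and only if the probability that two lineages have merged grows asymptotically linearly in time. In particular, the decay $2\gamma/ct^2$ of the nested Kingman coalescent is universal among such populations.
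\end{abstract}

\section{Introduction}

The genealogy of a large, well-mixed, neutral population is described by Kingman's coalescent \cite{kingman}, in which each pair of lineages merges at rate one. When started from infinitely many lineages, it has about $2/t$ of them at a small time $t$ \cite{aldous,bbl}. This formula is the baseline against which a lineages-through-time plot is read. It says that the number of ancestors is twice the reciprocal of the probability that two individuals have a common ancestor by time $t$.

Real populations are divided into species and spread out in space, and the number of ancestors has been computed one structure at a time. Blancas Ben\'itez, Rogers, Schweinsberg and Siri-J\'egousse \cite{brss} treated a Kingman gene tree inside a Kingman species tree of rate $c$, the basic example of the nested coalescents of \cite{bdls}. They found about $2\gamma/ct^2$ lineages, where $\gamma\approx3.45$ comes from a recursive distributional equation. Lambert and Schertzer \cite{ls} analysed the same model through a coagulation-transport equation, and Gui \cite{gui} studied Yule species trees. For migrating lineages there are results on finitely many colonies \cite{cms}, on large samples from one site of a graph \cite{abl}, and on Brownian lineages \cite{bms}. The exact decay of coalescing random walks is known on $\mathbb Z^d$ \cite{bg,vdbk}, and Hermon, Li, Yao and Zhang \cite{hlyz} obtained it for configuration models and for transitive graphs that satisfy a transience condition.

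We show here that a version of Kingman's formula survives under every population structure in which lineages move independently. The reciprocal of the pairwise coalescence probability is replaced by a capacity, and the expected number of ancestors is between one and two times that capacity. We also identify the exact speed for an arbitrary species tree, with or without gene flow. Finally, we take up the expectation expressed in \cite{brss} that their model describes many other populations. For the number of lineages, we give a necessary and sufficient condition for a homogeneous habitat to behave like a well-mixed one inside every species tree. The last result appears to be new even for a single species.

Our capacity estimate is modelled on Lyons's theorem for percolation on trees \cite{lyons}, and its proof is related to the first-hit argument of Benjamini, Pemantle and Peres \cite{bpp}. Oliveira \cite{oliveira} used the idea of testing a random lineage against an arbitrary fixed trajectory. The use of negative correlation to justify a rate equation goes back to Arratia \cite{arratia} and to van den Berg and Kesten \cite{vdbk}.

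The rest of this section defines the model and states the results. Section \ref{sec:general} treats general structured coalescents and proves the capacity estimate. Section \ref{sec:nested} uses these tools to obtain the exact asymptotics inside a species tree.

\subsection{Definition of the model}

Let $D$ be a countable set of demes. A single lineage moves in $D$ as a Markov chain, possibly inhomogeneous in time, with transition probabilities $P_{s,t}(x,y)$. Its paths are right-continuous with finitely many jumps on bounded intervals, and jumps at fixed times are allowed. Each deme has a coalescence rate $r(x)\in[0,\infty]$. The sample is a finite or infinite list $x_1,x_2,\dots$ of demes, and one lineage starts from each entry. The \emph{structured coalescent} (see \cite{notohara}) has two kinds of transition:
\begin{description}
\item[Migration] Distinct lineages move as independent copies of the chain.
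\item[Lineage mergers] Each pair of lineages in deme $x$ merges at rate $r(x)$. If $r(x)=\infty$, all lineages in $x$ merge at once.
\end{description}
This covers species trees and networks, gene flow, bottlenecks, Wright--Fisher models with any independent choice of parents, and coalescing random walks on graphs.

We will use the usual sequential construction. Lineage $k$ follows an independent copy $Y_k$ of the chain until it merges with a lineage already constructed, and it follows that lineage afterwards. The law of the result does not depend on the order of the sample.

Let $N_t(A)$ be the number of lineages in $A\subset D$ at time $t$, and put $N(t)=N_t(D)$. Fix $t$, let $X_i$ be the path of lineage $i$ on $[0,t]$, and write $i\sim j$ if $i=j$ or if the two lineages have merged by time $t$. A \emph{weight system} for $A$ is a family $f=(f_i)$ of bounded nonnegative measurable functions of a path. We require that they vanish on paths ending outside $A$, and that only finitely many are nonzero. Define
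$$M(f)=\sum_iE[f_i(X_i)],\qquad \En(f,g)=\sum_{i,j}E\big[f_i(X_i)g_j(X_j)\1_{\{i\sim j\}}\big],$$
and, with $0/0=0$,
\begin{equation}\label{capdef}
\Cp_t(A)=\sup_f\frac{M(f)^2}{\En(f,f)},\qquad \Cp_t=\Cp_t(D).
\end{equation}
Only the laws of samples of size two enter this definition.

A \emph{species tree} $\T$ is a right-continuous, coarsening family of partitions of a countable set of present-day species, called leaves. The blocks at time $t$ are the species at time $t$, and $S(t)$ is their number. The tree is deterministic unless we say otherwise. We consider two models inside it.
\begin{description}
\item[Well-mixed species] The demes are the species, lineages follow the tree, and $r\equiv1$. This is the multispecies coalescent. When $\T$ is a Kingman tree it is the model of \cite{brss}.
\item[Species with a habitat] A \emph{habitat} is a finite set $G$ with a time-homogeneous continuous-time Markov chain whose rates are invariant under a transitive group of permutations of $G$. Reversibility is not assumed. Every species has one individual at each site of $G$, and all individuals are sampled. Lineages move on $G$ and keep their sites at species mergers. Lineages at the same site of the same species merge at once.
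\end{description}
Forwards in time, each species of the second model evolves as a voter model, and a new species begins as a copy of its parent. The Moran population described in \cite{brss} is the case in which $G$ is a complete graph.

\subsection{Main Results}

Our first result requires no assumptions beyond the definition of the model.

\begin{Theo}\label{main}
For every structured coalescent, every sample, every $t>0$ and every $A\subset D$,
\begin{equation}\label{twosided}
\Cp_t(A)\le E[N_t(A)]\le2\,\Cp_t(A).
\end{equation}
If $\Cp_t(A)=\infty$ then $N_t(A)=\infty$ a.s., and otherwise $\Var(N_t(A))\le E[N_t(A)]$. If $\Cp_t$ is finite for all $t>0$ and tends to infinity as $t\to0$, then almost surely $N(t)/E[N(t)]\to1$ and
$$1\le\liminf_{t\to0}\frac{N(t)}{\Cp_t}\le\limsup_{t\to0}\frac{N(t)}{\Cp_t}\le2.$$
\end{Theo}

Neither constant in (\ref{twosided}) can be improved. The lower bound is attained when the genealogy is deterministic. For Kingman's coalescent we have $\Cp_t=1/(1-e^{-t})$, while $E[N(t)]\sim2/t$.

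The lower bound is the second moment method, and the content of the theorem is that this method never loses more than a factor of two. The proof also gives explicit upper bounds that need no spatial homogeneity.

\begin{Cor}\label{walks}
Suppose that $r\equiv\infty$ and that one lineage starts in each deme. Suppose the motion is time-homogeneous, with transition probabilities $p_s$, and reversible with respect to a measure $\pi$ with $\inf\pi>0$. Then for all $x$ and $t$,
$$P(x\mbox{ is occupied at time }t)\le\frac{4\pi(x)}{t}\,\sup_y\int_0^t\frac{p_s(y,y)}{\pi(y)}\,ds.$$
\end{Cor}

On $\mathbb Z^d$ this has the order found in \cite{bg}, in every dimension. On any infinite connected graph of bounded degree, the standard bound $p_s(y,y)=O(s^{-1/2})$ shows that each vertex is occupied with probability $O(t^{-1/2})$; see \cite{bfgjk} for earlier work on this probability. For a finite irreducible chain it gives
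$$E[N(t)]\le4+4t_{\rm hit}/t,$$
where $t_{\rm hit}$ is the largest mean hitting time of a state from stationarity. By Markov's inequality and restarting, the mean time to reach $k\ge16$ lineages is then at most $32t_{\rm hit}/k$. The corresponding bound in \cite{oliveira} has an additional mixing time term.

We turn to exact asymptotics. Suppose first that $r$ is bounded. For a finite sample, let $u$ be the nonnegative solution of
\begin{equation}\label{riccati}
u_t(y)=\sum_iP_{0,t}(x_i,y)-\frac12\int_0^t\sum_xr(x)u_s(x)^2P_{s,t}(x,y)\,ds.
\end{equation}
For well-mixed species this equation describes an electrical network. Give the branches of $\T$ resistance $1/2$ per unit length, and join each leaf to the ground by one unit resistor for each individual sampled there. Let $C(t)$ be the effective conductance between height $t$ and the ground. For infinite samples, $u$ and $C$ are the increasing limits over finite subsamples.

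\begin{Theo}\label{soft}
If $r\le r_*<\infty$, then for all $t$ and $y$,
$$u_t(y)\le E[N_t(y)]\le e^{r_*t/2}u_t(y).$$
In particular, for well-mixed species, every species tree and every sample satisfy $C(t)\le E[N(t)]\le e^{t/2}C(t)$. If the sample is infinite and $S(t)<\infty$ for all $t>0$, then
$$\lim_{t\to0}\frac{N(t)}{C(t)}=1\quad\mbox{a.s.}$$
\end{Theo}

The analogue of (\ref{riccati}) for Brownian lineages gives the speed in \cite{bms}. The bounds of Theorem \ref{soft} are uniform in the sample, so they also cover the transitions between the regimes of \cite{brss}. If every species is sampled infinitely often, then $2S(t)/t\le C(t)\le4S(t/2)/t$. Thus a species count of order $t^{-a}$ always produces a gene count of order $t^{-a-1}$, and $d$ nested Kingman coalescents have of order $t^{-d}$ lineages.

Now consider species with a habitat. Let $F(t)$ be the probability that two lineages of one species, started at independent uniform sites, have met by time $t$. For a species tree with a single species at time $t$, put
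\begin{equation}\label{thomson}
R(\T)=\inf_\mu\int_0^t\sum_{v\text{ a species at time }s}\mu(v)^2\,ds,
\end{equation}
where $\mu$ ranges over finitely supported probability measures on the leaves. By Thomson's principle \cite{lp}, this is the effective resistance between height $t$ and the leaves when the resistance of a branch is its length. We have $0\le R(\T)\le t$.

\begin{Theo}\label{habitat}
Let $G_j$ be any sequence of habitats and let $t_j>0$. The following statements about the limit $j\to\infty$ are equivalent.
\begin{enumerate}
\item[(a)] $F_j(xt_j)/F_j(t_j)\to x$ for all $x\in(0,1]$.
\item[(b)] Uniformly over all species trees $\T$ with one species at time $t_j$,
$$\frac{2}{F_j(t_j)\,E[N(t_j)]}-\frac{R(\T)}{t_j}\to0.$$
\item[(c)] In a single species, $F_j(t_j)\,E[N(xt_j)]\to2/x$ for all $x\in(0,1]$.
\end{enumerate}
When they hold, $N(t_j)/E[N(t_j)]\to1$ in probability, uniformly in $\T$.
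\end{Theo}

Write $a_j\ll b_j$ if $a_j/b_j\to0$. Consider an irreducible reversible habitat with relaxation time $t_{\rm rel}$ and mean meeting time $t_{\rm meet}$ from stationarity. The inequality $|1-F(s)-e^{-s/t_{\rm meet}}|\le t_{\rm rel}/t_{\rm meet}$ of Aldous and Brown \cite{ab} gives (a) whenever $t_{\rm rel}\ll t_j\ll t_{\rm meet}$. In that range, therefore, coalescing random walks on \emph{any} sequence of finite connected vertex-transitive graphs satisfy
$$N(t_j)\sim2t_{\rm meet}/t_j\quad\mbox{in probability}.$$
This was proved in \cite{hlyz} under the further hypothesis that $t_{\rm meet}=O(|G_j|)$ for the walk of unit jump rate. Large tori of dimension $d\ge2$ give back the constants of \cite{bg}.

Our last result is the universality of the nested Kingman speed. Here $\gamma$ is the constant of \cite{brss}.

\begin{Cor}\label{universal}
Suppose that (a) holds. Let the species tree be a Kingman coalescent of rate $c_j$ started from $s_j\le\infty$ species, with $1/s_j\ll c_jt_j\ll1$. Then
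$$c_jt_jF_j(t_j)\,N(t_j)\to2\gamma\quad\mbox{in probability}.$$
\end{Cor}

For Moran populations of size $n$ we have $F(t)=1-(1-1/n)e^{-2t/n}$, so (a) holds for $1\ll t\ll n$. Provided $1/s\ll ct\ll1$, the whole population then has about $\gamma n/ct^2$ ancestors. Convergence of the genealogies of fixed finite samples would give no information at these times.

\subsection{Heuristics and examples}

To see where the factor of two comes from, let each ancestor at time $t$ send a unit of mass towards the sample, dividing it equally at every branch point. The total mass received is $N(t)$. Let $f_i$ be the expected share of individual $i$ given the path of its lineage. Suppose we now learn that $j$ is a relative of $i$. This adds one branch point above $i$, which costs $i$ at most half of its share. The branch of $j$ has one other effect: it intercepts lineages that might have joined $i$, and this can only help $i$. So the weights $f_i$ overestimate the true shares by at most a factor of two, even among relatives, and their energy is at most twice their mass.

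The weights must be allowed to depend on the paths. Suppose $n$ lineages start in separate demes, and each moves with probability $1/2$ to one common deme with $r=\infty$. About $n/2$ lineages remain, but constant weights give at most $4$ in (\ref{capdef}).

For well-mixed species the paths are deterministic. At small times, $P(i\sim j)$ is close to the time that $i$ and $j$ spend in the same species. For large samples $\En$ is therefore close to the energy in (\ref{thomson}), and $\Cp_t\approx C(t)/2$. Theorem \ref{soft} says that the upper bound in (\ref{twosided}) is then attained asymptotically. This also explains the constant in \cite{brss}. There $\gamma=E[W]$, and the equation for $W$ says that ${\cal C}=W/2$ satisfies
$${\cal C}=_{\rm d}\Big(1-U+\frac{U}{{\cal C}_1+{\cal C}_2}\Big)^{-1},$$
with $U$ uniform on $[0,1]$. This is the series-parallel rule, and ${\cal C}$ is the conductance of the reduced random tree studied by Curien and Le Gall \cite{clg}.

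Condition (a) fails in one-dimensional habitats such as a coastline. We do not find the exact constant there, but Lemma \ref{apriori} gives the order of magnitude. On a cycle of length $L$ we have $F(t)\asymp\sqrt t/L$ for $1\le t\le L^2$. With a Kingman species tree as in Corollary \ref{universal}, the number of lineages is then of order $L/ct^{3/2}$.

\section{Results on the Structured Coalescent}\label{sec:general}

\subsection{The share of an individual}

In this subsection the sample is finite and $t$ is fixed. For an individual $i$ and $s\in[0,t]$, let $d_s$ be the number of other lineages, distinct just before time $s$, that merge with the lineage of $i$ at time $s$. At time zero all sampled individuals count as distinct. The \emph{share} of $i$ is
$$w_i=\prod_{s\le t}\frac1{1+d_s}.$$
It is the mass that $i$ receives under the equal division described above. Therefore
\begin{equation}\label{kraft}
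\sum_{i:\,i\sim j}w_i=1\qquad\mbox{for every }j.
\end{equation}

\begin{Lemma}\label{share}
Let $i\ne j$, and let $\tau$ be the time at which their lineages merge. On the event $\{\tau\le t\}$,
$$E[w_i\,|\,X_i,X_j,\tau]\ge\tfrac12E[w_i\,|\,X_i].$$
\end{Lemma}

\begin{proof}
Let $w_i'$ be the share of $i$ in the genealogy of the sample with $j$ removed. Removing an individual cannot increase any $d_s$, so $w_i'\ge w_i$. It is therefore enough to prove the inequality with $w_i'$ on the right-hand side.

Fix $X_i$, $X_j$ and $\tau$, and consider two systems formed by the remaining individuals. In both, lineages move and merge with one another by the usual rules. In System I, a lineage in the same deme $x$ as $X_i$ is also absorbed by $X_i$ at rate $r(x)$, which means at once if $r(x)=\infty$. In System II, lineages are absorbed by $X_i$ in the same way, and before time $\tau$ they are absorbed by $X_j$ as well. Let $d_s^{\rm I}$ and $d_s^{\rm II}$ be the numbers absorbed by $X_i$ at time $s$. The sequential construction, begun with $i$ or with $i$ and $j$, gives
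$$E[w_i'\,|\,X_i]=E\prod_{s\le t}\frac1{1+d^{\rm I}_s},\qquad E[w_i\,|\,X_i,X_j,\tau]=E\prod_{s\le t}\frac1{1+d^{\rm II}_s+\1_{\{s=\tau\}}}.$$

We couple the two systems. Run System I with all lineages initially marked. A marked lineage in the same deme $x$ as $X_j$ before time $\tau$ loses its mark at rate $r(x)$. The result of a merger is marked if one of the merging lineages was marked. Distinct marked lineages then move independently, merge at the usual rates, and are unaffected by unmarked lineages. Hence they form System II. In this coupling $d_s^{\rm II}\le d_s^{\rm I}$ for all $s$. The result follows because $2+d\le2(1+d)$ for $d\ge0$.
\end{proof}

\begin{Prop}\label{key}
Define a weight system by $f_i(X_i)=E[w_i\,|\,X_i]\1_{\{X_i(t)\in A\}}$. Then $0\le f_i\le1$ and $M(f)=E[N_t(A)]$. Moreover, every weight system $g$ for $A$ satisfies
\begin{equation}\label{keyeq}
\En(f,g)\le2M(g).
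\end{equation}
\end{Prop}

\begin{proof}
The formula for $M(f)$ follows from (\ref{kraft}). By (\ref{kraft}) again,
$$M(g)=\sum_{i,j}E\big[w_i\,g_j(X_j)\1_{\{i\sim j\}}\big].$$
For $i\ne j$, Lemma \ref{share} shows that the summand is at least half the corresponding term of $\En(f,g)$. For $i=j$ it equals that term.
\end{proof}

\subsection{Negative correlation}

The next lemma is of a known type; see \cite{arratia,vdbk}. We include a proof that covers our setting. Write $m_t(y)=E[N_t(y)]$.

\begin{Lemma}\label{negcor}
For a finite sample and any demes $y_1,\dots,y_k$, the expected number of ordered $k$-tuples of distinct lineages located at $y_1,\dots,y_k$ at time $t$ is at most $m_t(y_1)\cdots m_t(y_k)$. In particular, $\Var(N_t(A))\le E[N_t(A)]$.
\end{Lemma}

\begin{proof}
We first treat a discrete model. Let $t/h$ be an integer. Divide deme $x$ into $\lceil1/(hr(x)+h^2)\rceil$ slots, or into one slot if $r(x)=\infty$. At each multiple of $h$, every lineage chooses a uniform slot of its current deme, and lineages in the same slot merge. Before the first step, give each individual a slot of its own.

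A family of random variables is \emph{negatively associated} if bounded increasing functions of disjoint subfamilies have nonpositive covariance. The indicators of the possible outcomes of one random choice have this property, and so does a union of independent negatively associated families \cite{jp}. We claim that the vector $\eta$ of indicators of occupied slots is negatively associated at every step. It is deterministic initially.

To make one step, let every slot $\sigma$ independently choose its next slot, and let $\zeta_{\sigma\sigma'}$ indicate that it chooses $\sigma'$. The new vector is $\eta'(\sigma')=\max_\sigma\eta(\sigma)\zeta_{\sigma\sigma'}$. Let $\phi$ and $\psi$ be bounded increasing functions of $\eta'$ on disjoint sets $B$ and $B'$. Given $\zeta$, they are increasing functions of $\eta$ on disjoint sets, so
$$E[\phi\psi\,|\,\zeta]\le E[\phi\,|\,\zeta]\,E[\psi\,|\,\zeta].$$
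The two factors are increasing functions of the $\zeta_{\sigma\sigma'}$ with $\sigma'\in B$ and $\sigma'\in B'$ respectively. Since $\zeta$ is negatively associated, the claim follows by induction.

The probability that $k$ distinct slots are occupied is thus at most the product of the $k$ occupation probabilities. Summing over slots proves the first assertion for the discrete model.

Now build the discrete and continuous models from the same paths $Y_i$, with each merged lineage following the path of its smallest label. These paths are right-continuous and have finitely many jumps. Given the paths, the law of the partition at time $t$ in the discrete model therefore converges to that in the continuous model as $h\to0$. All counts are bounded, so the inequality passes to the limit. The case $k=2$ gives $E[N_t(A)(N_t(A)-1)]\le E[N_t(A)]^2$, which is the variance bound.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

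\begin{proof}[Proof of Theorem \ref{main}]
Both $\Cp_t(A)$ and $N_t(A)$ are increasing limits over finite subsamples, so it suffices to prove (\ref{twosided}) for a finite sample. For any weight system $g$, group the individuals by their ancestor at time $t$. Only ancestors in $A$ contribute, so the Cauchy--Schwarz inequality gives
$$\sum_ig_i(X_i)\le N_t(A)^{1/2}\Big(\sum_{i,j}g_i(X_i)g_j(X_j)\1_{\{i\sim j\}}\Big)^{1/2}.$$
Taking expectations and using Cauchy--Schwarz again, $M(g)^2\le E[N_t(A)]\,\En(g,g)$. This is the lower bound. For the upper bound, take $g=f$ in Proposition \ref{key} to get
$$\Cp_t(A)\ge\frac{M(f)^2}{\En(f,f)}\ge\frac{M(f)}2=\frac{E[N_t(A)]}2.$$

If $E[N_t(A)]<\infty$, the variance bound of Lemma \ref{negcor} extends to the full sample by monotone convergence. Otherwise, Chebyshev's inequality for large finite subsamples shows that $N_t(A)=\infty$ a.s.

For the last assertion, fix $\lambda>1$ and let $I_k$ be the interval of times at which $\lambda^k\le E[N(t)]<\lambda^{k+1}$. For $t\in I_k$, each of the events $\{N(t)>\lambda^{k+2}\}$ and $\{N(t)<\lambda^{k-1}\}$ has probability $O(\lambda^{-k})$, uniformly in $t$. Both events are monotone in $t$, so the same bound holds for their unions over $t\in I_k$. Apply the Borel--Cantelli lemma and let $\lambda\downarrow1$.
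\end{proof}

\subsection{Proof of Corollary \ref{walks}}

We first record a form of Proposition \ref{key} that will also be needed without reversibility.

\begin{Lemma}\label{target}
Suppose that $r\equiv\infty$ and that one lineage starts in each deme. Suppose the motion is time-homogeneous and has an invariant measure $\pi$ with $\inf\pi>0$. If every path $\omega$ satisfies
$$2\iint_{0<s<s'<t}\frac{p_{s'-s}(\omega_s,\omega_{s'})}{\pi(\omega_{s'})}\,ds\,ds'\le J,$$
then $E[N_t(x)]\le2\pi(x)J/t^2$ for every $x$.
\end{Lemma}

\begin{proof}
Let $D_n$ be finite sets increasing to $D$, and put
$$H_n(\omega)=\sum_{y\in D_n}\pi(y)P_y(Y_s=\omega_s\mbox{ for some }s\le t).$$
Under the measure $\sum_y\pi(y)P_y$, the variable $\int_0^t\1_{\{Y_s=\omega_s\}}\pi(\omega_s)^{-1}ds$ has integral $t$, and its square has integral at most $J$. By Cauchy--Schwarz, $\lim_nH_n(\omega)\ge H:=t^2/J$ for every $\omega$.

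Apply Proposition \ref{key} to the sample $D_n$, with $A=\{x\}$ and $g_y(\omega)=\pi(y)\1_{\{\omega_t=x\}}$. Then $M(g)\le\pi(x)$, and the sequential construction gives $\En(f,g)=\sum_{y\in D_n}E[f_y(X_y)H_n(X_y)]$. Writing $N^{(n)}$ for the count in this sample and using $f_y\le1$, we obtain
$$2\pi(x)\ge H\,E[N^{(n)}_t(x)]-\sum_{y\in D}E_y\big[(H-H_n(Y))^+\1_{\{Y_t=x\}}\big].$$
Since $\sum_yp_t(y,x)\le\pi(x)/\inf\pi<\infty$, the last sum tends to zero by dominated convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{walks}]
The kernel $k_s(y,z)=p_s(y,z)/\pi(z)$ is symmetric and positive semidefinite, so $2k_s(y,z)\le k_s(y,y)+k_s(z,z)$. Lemma \ref{target} therefore applies with $J=2t\sup_y\int_0^tk_s(y,y)\,ds$.
\end{proof}

\section{Results on Nested Coalescents}\label{sec:nested}

\subsection{Proof of Theorem \ref{soft}}

\begin{proof}[Proof of Theorem \ref{soft}]
Take a finite sample. We use the following comparison principle. If $\kappa$ is bounded and $\sigma\ge0$, then the solution of
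\begin{equation}\label{linear}
z_t(y)=\int_0^t\sum_x\big(\sigma_s(x)-\kappa_s(x)z_s(x)\big)P_{s,t}(x,y)\,ds
\end{equation}
is nonnegative. Indeed, a solution bounded in $\ell^1(D)$ is unique by Gronwall's lemma, and it is given by the Feynman--Kac formula. The same holds with a nonnegative initial term. Together with Picard iteration in $\ell^1(D)$, this shows that (\ref{riccati}) has a unique nonnegative solution, which increases with the sample.

Put $\psi_s(x)=E[N_s(x)(N_s(x)-1)]$. In the sequential construction, the lineages at time $t$ are the paths $Y_k$ that have not yet merged into an earlier lineage. Mergers in $x$ occur with mean intensity $r(x)\psi_s(x)/2$. Subtracting the merged paths from all paths, we see that $m$ satisfies (\ref{riccati}) with $\psi$ in place of $u^2$. Jensen's inequality and Lemma \ref{negcor} give
$$m^2-m\le\psi\le m^2.$$
The difference $m-u$ solves (\ref{linear}) with $\kappa=r(m+u)/2$ and $\sigma=r(m^2-\psi)/2$. Hence $m\ge u$.

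Next, $\tilde m_s=e^{-r_*s/2}m_s$ satisfies (\ref{riccati}) with $ru^2/2$ replaced by
$$\ell=\tfrac12e^{-r_*s/2}(r_*m+r\psi)\ge\tfrac12e^{-r_*s/2}rm^2\ge\tfrac12r\tilde m^2.$$
So $u-\tilde m$ solves (\ref{linear}) with $\kappa=r(u+\tilde m)/2$ and $\sigma=\ell-r\tilde m^2/2$. Hence $u\ge\tilde m$. Both bounds extend to infinite samples by monotone convergence.

On a species tree, $u$ starts from the sample sizes and adds at species mergers, while $1/u$ grows at rate $1/2$ along a branch. These are the parallel and series rules, so $\sum_yu_t(y)=C(t)$. For an infinite sample we have $C(t)\ge2/t$, and grounding the tree at height $t/2$ gives $C(t)\le4S(t/2)/t$. The almost sure limit now follows from Theorem \ref{main}.
\end{proof}

\subsection{Pairs of lineages in a habitat}

Fix a habitat $G$ and a site $o$. By transitivity the matrices $p_s$ are doubly stochastic. Let $\tau_{xy}$ be the meeting time of independent lineages from $x$ and $y$, and define
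$$V(s)=\sum_yP(\tau_{oy}\le s)=|G|F(s),\qquad q(s)=\sum_yp_s(o,y)^2,\qquad Q(s)=\int_0^sq.$$
We have $V(0)=1$. The increment $F(s+a)-F(s)$ is the probability that a stationary pair meets during $(s,s+a]$ and not during $[0,s]$. This decreases with $s$, so $V$ is concave, and in particular $V(s/2)\ge V(s)/2$.

The function $q$ is nonincreasing, because doubly stochastic matrices contract $\ell^2$. Every row and every column of $p_s$ has squared norm $q(s)$. By Cauchy--Schwarz, $p_s(y,z)\le q(s/2)$, and two independent lineages are together at time $s$ with probability at most $q(s)$.

The probability that independent lineages from $o$ and $y$ are together at a given time sums to one over $y$. Decomposing at $\tau_{oy}$ and integrating over time, we get
\begin{equation}\label{renewal}
\int_0^TV(T-s)q(s)\,ds=T\qquad\mbox{for all }T>0.
\end{equation}

By symmetry, all sites of a given species at a given time are occupied with the same probability. We call it the \emph{density} of the species.

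\begin{Lemma}\label{apriori}
In a single species, the density at time $t$ lies between $1/V(t)$ and $16/V(t)$. In any species tree, if a species $v$ at time $t$ contains $K_v$ of the species at time $t/2$, then its density $\rho_v$ satisfies
\begin{equation}\label{rhobounds}
1\le V(t)\rho_v\le32K_v.
\end{equation}
Consequently $S(t)\le F(t)E[N(t)]\le32S(t/2)$.
\end{Lemma}

\begin{proof}
Constant weights give $\Cp_t\ge|G|/V(t)$, which is the first lower bound. Lemma \ref{target} applies with $\pi\equiv1$ and $J=2t\int_0^tq(s/2)\,ds\le4tQ(t)$. Equation (\ref{renewal}) with $T=2t$ gives $V(t)Q(t)\le2t$. So the density is at most $8Q(t)/t\le16/V(t)$.

For the lower bound in (\ref{rhobounds}), sample only one leaf below $v$. For the upper bound, note that the lineages present in any one species at time $t/2$ evolve afterwards, by themselves, as in a single species. They contribute at most $16/V(t/2)\le32/V(t)$ to $\rho_v$.
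\end{proof}

From now on we consider the sequence of Theorem \ref{habitat}. We drop the index $j$ from $G$, $t$, $F$, $V$, $q$ and $Q$, and write $v_j(x)=V(xt)/V(t)$. Under (a), monotonicity shows that $v_j(x)\to x$ uniformly on $[0,1]$. In particular $V(t)\to\infty$. The next lemma shows that (a) also makes late meetings unlikely from every pair of starting sites.

\begin{Lemma}\label{late}
Assume (a). For every $\delta\in(0,1)$,
$$\theta_j(\delta):=\max_{x,y}P(\delta t<\tau_{xy}\le t)\to0.$$
\end{Lemma}

\begin{proof}
Two independent lineages spend an expected time at most $tq(\delta t)$ together during $[\delta t,(1+\delta)t]$. Given a meeting during $(\delta t,t]$, this expected time is at least $Q(\delta t)$. Thus $\theta_j(\delta)\le tq(\delta t)/Q(\delta t)$.

Let $\nu_j(dx)=V(t)q(xt)\,dx$. Equation (\ref{renewal}) says that
$$\int_0^av_j(a-x)\,\nu_j(dx)=a,\qquad0<a\le1.$$
Taking $a=1$ shows that the $\nu_j$ are bounded on compact subsets of $[0,1)$. Any vague limit $\nu$ on $[0,1)$ satisfies $\int(a-x)^+\nu(dx)=a$ for $a<1$, and so is the unit mass at zero. It follows that
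$$\frac{V(t)Q(\delta t)}t=\nu_j[0,\delta]\to1,\qquad V(t)q(\delta t)\le\frac2\delta\,\nu_j[\delta/2,\delta]\to0,$$
which proves the lemma.
\end{proof}

\subsection{Mergers of ancestral lines along a branch}

Call a random subset of $G$ \emph{admissible} if it is the set of occupied sites of one species, at some fixed time, in a species tree with finitely many leaves. We also allow the lineages of a species to have been deleted independently, with a common probability, at finitely many fixed times. Deletion can be represented as migration to an extra deme, so Lemma \ref{negcor} applies to admissible sets.

\begin{Lemma}\label{onestep}
Start a single species from an admissible set of density $\rho$, and let $\rho'$ be its density a time $ht$ later, where $0<h<1$. Then
$$\rho^2\big(V(ht)-V(h^2t)\big)-\rho\,\theta_j(h^2)-\rho^3V(ht)^2\le2(\rho-\rho')\le\rho^2V(ht).$$
\end{Lemma}

\begin{proof}
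Put $s=ht$. If $k$ of the initial lineages merge into one, the count drops by $k-1$, and
$$\binom k2-\binom k3\le k-1\le\binom k2.$$
So it is enough to estimate the expected numbers of pairs and triples of initial lineages that have merged by time $s$.

For $x\ne y$, let $\rho_2(x,y)$ be the probability that both sites are initially occupied. Twice the expected number of merged pairs is
\begin{equation}\label{pairs}
\sum_{x\ne y}\rho_2(x,y)P(\tau_{xy}\le s).
\end{equation}
Lemma \ref{negcor} gives $\rho_2\le\rho^2$, and the upper bound follows.

The initial number of lineages has nonnegative variance, so $\sum_{x\ne y}(\rho^2-\rho_2(x,y))\le|G|\rho$. All terms of this sum are nonnegative. Keeping only the event $\{h^2t<\tau_{xy}\le s\}$, we find that (\ref{pairs}) is at least
$$|G|\Big(\rho^2\big(V(s)-V(h^2t)\big)-\rho\,\theta_j(h^2)\Big).$$

Finally, three lineages from distinct sites $x,y,z$ move independently until two of them meet. Suppose those from $x$ and $y$ meet first, and condition on the time and place. By double stochasticity, the law of the position of the third lineage, summed over $z$, is at most counting measure. Its probability of joining the other two by time $s$ therefore sums to at most $V(s)$. Hence the probability that all three merge, summed over ordered triples, is at most $3|G|V(s)^2$. By Lemma \ref{negcor}, the expected number of merged unordered triples is at most $|G|\rho^3V(s)^2/2$. This gives the lower bound.
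\end{proof}

For a species of density $\rho$, we call $b=2/(V(t)\rho)$ its \emph{scaled resistance}. The following is the series rule.

\begin{Prop}\label{series}
Assume (a). For each $j$, start a single species from any admissible set, and let $b_j(x)$ be its scaled resistance a time $xt$ later. If $b_j(0)\to b\in[0,\infty)$, then $b_j(x)\to b+x$ for all $x\in(0,1]$.
\end{Prop}

\begin{proof}
Suppose first that $b>0$. The functions $a_j=2/b_j$ are nonincreasing and bounded by a constant $K$. By Helly's theorem, every subsequence has a further subsequence that converges pointwise on $[0,1]$, say to $a$. Multiply the inequalities of Lemma \ref{onestep} by $V(t)$ and use (a) and Lemma \ref{late}. We get
$$\Big|a(x)-a(x+h)-\frac h2\,a(x)^2\Big|\le(K^2+K^3)h^2$$
whenever $0<h<1$ and $0\le x\le1-h$. So $a$ is Lipschitz and solves $a'=-a^2/2$ with $a(0)=2/b$. Thus $2/a(x)=b+x$.

Now let $b=0$. Deleting lineages at the start can only increase $b_j(x)$. Delete them so that the initial scaled resistance becomes $\eps$. The first case gives $\limsup b_j(x)\le\eps+x$, and hence $\limsup b_j(x)\le x$.

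In the other direction, take $0<\delta<x$. Lemma \ref{apriori} gives $b_j(\delta)\ge v_j(\delta)/8$, so all limit points of $b_j(\delta)$ lie in $[\delta/8,\delta]$. Applying the first case from time $\delta t$ along subsequences, we obtain $\liminf b_j(x)\ge x-\delta$. Let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{habitat}}

\begin{proof}[Proof of Theorem \ref{habitat}]
\emph{(a) implies (b).} We must show that the scaled resistance of the top species is $R(\T)/t+o(1)$, uniformly in $\T$. Both quantities are monotone limits over finite sets of leaves, so we may assume that $\T$ is finite.

Fix $h$ with $1/h$ an integer, and suppose first that all species mergers occur at multiples of $ht$. We use induction over these finitely many times. The claim is that the scaled resistance of each species differs by $o(1)$ from $R/t$, uniformly over trees and species, where $R$ is the resistance of the subtree below it. At time zero the two values are $2/V(t)$ and $0$. Along a branch, $R/t$ increases by $h$. The scaled resistance increases by $h+o(1)$ by Proposition \ref{series}, and the error is uniform because that proposition allows any sequence of admissible sets.

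Suppose next that species with densities $\rho_1,\dots,\rho_k$ merge. Their configurations are independent, so the new density is $\rho=1-\prod_i(1-\rho_i)$. Since $1/(1-e^{-z})\le1+1/z$,
$$\frac1{\sum_i\rho_i}\le\frac1\rho\le1+\frac1{\sum_i\rho_i}.$$
The new scaled resistance is therefore within $2/V(t)$ of $(\sum_i1/b_i)^{-1}$, where the $b_i$ are the old ones. Just before the merger each $R_i/t$ lies in $[h,1]$, so $b_i=(1+o(1))R_i/t$ uniformly in $i$. The parallel rule completes the induction, with an error that does not depend on $k$.

For a general finite tree, let $\T^+$ be obtained by delaying each species merger to the next multiple of $ht$, and $\T^-$ by advancing it to the previous one. Delaying species mergers can only increase the expected number of lineages. To see this, run the process in the delayed tree with all lineages marked, and let marks be inherited at mergers. Whenever several marked lineages would have merged in the original tree, keep the mark on only one of them. The marked lineages then have the law of the process in the original tree.

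So the density for $\T$ lies between those for $\T^-$ and $\T^+$. The integrand in (\ref{thomson}) is nondecreasing in $s$ with values in $[0,1]$, which gives $|R(\T^\pm)-R(\T)|\le ht$. The error in (b) is thus at most $h+o(1)$, and $h$ can be arbitrarily small.

\emph{(b) implies (c).} For $x=1$, take a tree with one leaf. For $x<1$, let infinitely many leaves merge at time $(1-x)t$. Then every site is occupied at that time, and $R(\T)=xt$.

\emph{(c) implies (a).} Along a subsequence, the concave functions $v_j$ converge on $(0,1]$ to a concave function $v$ with $v(1)=1$. Lemma \ref{apriori} and (c) give $v(x)\le8x$. So $v(x)/x$ increases to a limit $\kappa\in[1,8]$ as $x\downarrow0$. Choose $\eps_j\to0$ so slowly that $v_j(x\eps_j)/\eps_j\to\kappa x$ for all $x\in(0,1]$, and
$$\eps_jF(t)\,E[N(\eps_jt)]\to2.$$
Then (a) holds for the times $\eps_jt$. By the implications already proved, $F(\eps_jt)E[N(\eps_jt)]\to2$. Comparing the two limits gives $\kappa=1$, and therefore $v(x)=x$.

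Finally, under (a) we have $F(t)-F(t/2)\le\theta_j(1/2)\to0$, and so $F(t)\to0$. Lemma \ref{apriori} gives $E[N(t)]\ge1/F(t)$. The variance bound of Theorem \ref{main} now gives the last assertion.
\end{proof}

\subsection{Proof of Corollary \ref{universal}}

We use Theorem 1 of \cite{brss} in the following special case. Suppose that the species are well-mixed and sampled infinitely often, and that they merge at rate one starting from $s_j$ species. If $1/s_j\ll t_j'\ll1$, then $(t_j')^2N(t_j')\to2\gamma$ in probability.

\begin{proof}[Proof of Corollary \ref{universal}]
All limits below are in probability, and we write $c=c_j$. Let $R_v$ be the resistance (\ref{thomson}) of the subtree below a species $v$ at time $t$. With infinite samples, $C(t)=\sum_v2/R_v$. Apply Theorem \ref{soft} and the variance bound conditionally on the species tree. They allow us to replace $N$ by $C$ in the result just quoted. Taking $t_j'=ct$ and rescaling time, we obtain
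\begin{equation}\label{kingcond}
ct\sum_v\frac{2t}{R_v}\to2\gamma.
\end{equation}

In the model with a habitat, $F(t)E[N(t)\,|\,\T]=\sum_vV(t)\rho_v$. Define $K_v$ as in Lemma \ref{apriori}. By (\ref{thomson}), $R_v\ge t/(2K_v)$. For fixed $K$, Theorem \ref{habitat} therefore gives $V(t)\rho_v-2t/R_v\to0$ uniformly over the species with $K_v\le K$. For the other species we use (\ref{rhobounds}). Thus
\begin{equation}\label{error}
\sum_v\Big|V(t)\rho_v-\frac{2t}{R_v}\Big|\le o(1)S(t)+36\sum_vK_v\1_{\{K_v>K\}}.
\end{equation}

We have $ctS(t)\to2$ and $ctS(t/2)\to4$; see Section 2.1 of \cite{brss}. Given $S(t/2)=n$ and $S(t)=l$, the numbers $K_v$ in random order form a uniform composition of $n$ into $l$ positive parts \cite{kingman}. Each of them exceeds $k$ with probability
$$\binom{n-1-k}{l-1}\Big/\binom{n-1}{l-1}\le\Big(1-\frac{l-1}{n-1}\Big)^k.$$
With probability tending to one, this is at most $(2/3)^k$ for all $k$. On that event, the last sum in (\ref{error}) has conditional mean $O(K(2/3)^K)S(t)$. Letting $j\to\infty$ and then $K\to\infty$, we see that $ct$ times the left-hand side of (\ref{error}) tends to zero.

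Together with (\ref{kingcond}), this gives $ctF(t)E[N(t)\,|\,\T]\to2\gamma$. The conditional mean tends to infinity, and by Theorem \ref{main} it bounds the conditional variance. Chebyshev's inequality completes the proof.
\end{proof}

\end{document}
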